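\documentclass[12pt,reqno]{article}
\usepackage{times,amsmath,amssymb,amsthm,bm,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{propn}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\pa}{\partial}
\newcommand{\bpa}{\bar\partial}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\BP}{\mathbb P}
\newcommand{\CH}{\mathcal H}
\newcommand{\CO}{\mathcal O}
\newcommand{\CV}{\mathcal V}
\newcommand{\bH}{\mathbf H}
\newcommand{\sS}{\mathsf S}
\newcommand{\sW}{\mathsf W}
\newcommand{\sL}{\mathsf L}
\newcommand{\sT}{\mathsf T}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ad}{\operatorname{ad}}
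\newcommand{\hyp}{\chi_{\rm hyp}}

\begin{document}
\title{Analytic Langlands Correspondence for $\mathrm{PGL}(2,\BC)$\\ in Arbitrary Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
\begin{center}{\bf Abstract}\end{center}
{\small
Etingof, Frenkel and Kazhdan conjectured that the Hecke operators acting on half-densities on the moduli space of bundles on a Riemann surface are compact, and that their spectrum is parametrised by real opers. We prove both statements for $\mathrm{PGL}(2,\BC)$, for every genus $g$ and every number $n\geq0$ of punctures with $3g-3+n>0$. The punctures may carry arbitrary spherical unitary principal series. We show that the Hecke operators satisfy an operator version of the Liouville equation, which bounds them in terms of the hyperbolic metric and fixes the normalisation of their eigenvalues. An isometric Separation of Variables transformation then shows that the spectrum is discrete and simple, and that every real oper occurs.
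}
\end{quote}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The analytic Langlands correspondence of Etingof, Frenkel and Kazhdan \cite{EFK1,EFK2}, which refines a proposal of Teschner \cite{Te}, concerns the Hilbert space of half-densities on the moduli space of holomorphic $G$-bundles on a Riemann surface. This space carries commuting integral operators labelled by the points of the surface, the Hecke operators. They are conjectured to be compact, to have no common kernel, and to have a joint spectrum parametrised by the opers with real monodromy \cite[Conjectures 1.2 and 1.11]{EFK2}.

For $G=\mathrm{PGL}(2,\BC)$ in genus zero, compactness and the passage from eigenvalues to real opers were established in \cite{EFK3,EFK4}. That all real opers occur was shown for four and five punctures in \cite{EFK1,EFK3}. Ambrosino and Teschner \cite{AT} extended this to any number of punctures, for principal series parameters $j_r\neq-\frac12$, and suggested that their method should generalise to higher genus. Klyuev \cite{Kl} proved compactness in genus one. In genus at least two, to our knowledge, even the boundedness of the Hecke operators has been open.

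We prove the correspondence for $\mathrm{PGL}(2,\BC)$ in all genera, with or without punctures, and including the case $j_r=-\frac12$.

Our starting point, as in \cite{AT}, is the Separation of Variables (SoV) transformation. It originates in Sklyanin's work on the Gaudin model \cite{Sk}, and Frenkel \cite{Fr} recognised it as a form of Drinfeld's construction of automorphic forms \cite{Dr}. Its extension to higher genus was conjectured in \cite{Te}, worked out classically in \cite{DT}, and outlined at the quantum level in \cite[Section 3.3]{GT}; see also \cite{KO}. In positive genus there are two obstacles to using it. The spectral theory of the Hecke operators is missing, and the transformation is an isometry but is no longer onto.

We overcome the first obstacle by studying the collision of two Hecke modifications. A quadratic cone appears, and its vertex produces an operator version of the Liouville equation. Ahlfors' form of the Schwarz lemma \cite{Ah} turns this identity into a sharp norm bound. The SoV transformation then shows that averaged products of Hecke operators are Hilbert--Schmidt, a property of the kind conjectured by Kontsevich (see \cite[Section 1.2]{EFK2}). For the second obstacle we prove an analytic version of Drinfeld's descent theorem. The oper equation says precisely that the Fourier transform of a product of solutions is constant along the fibres of a map to the moduli space of bundles.

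The argument is specific to rank one and to the complex numbers. The conjectures for groups of higher rank and for other local fields are not addressed here.

\section{Analytic Langlands correspondence}

Let $X$ be a compact connected Riemann surface of genus $g$ with canonical bundle $K$. Let $Z=z_1+\dots+z_n$ be a reduced divisor, possibly empty, and put $C=X\setminus Z$. We assume
\[
d:=3g-3+n\geq1,
\]
which implies $2g-2+n>0$. We fix parameters $j_r=-\frac12+\ii s_r$ with $s_r\in\BR$.

For a line bundle $M$, the bundle $|M|^a$ has as transition functions the $a$-th powers of the absolute values of those of $M$. The density $|du|^2$ is Lebesgue measure $d^2u$. We write $\la(\mathcal F)=\det H^0(\mathcal F)\otimes\det H^1(\mathcal F)^{-1}$. Signs in isomorphisms of determinant lines will play no role.

\subsection{The Hilbert space}

Let $\Bun$ be the stack of rank two bundles $E$ on $X$ with lines $\ell_r\subset E_{z_r}$, up to tensoring with line bundles. It is smooth of dimension $d$. Its two components $\Bun_i$, $i=0,1$, will be labelled by $\deg E\equiv g-1+i \pmod 2$. With $T_r=\Hom(\ell_r,E_{z_r}/\ell_r)$ one has $K_{\Bun}=\la(\ad E)\otimes\bigotimes_rT_r^{-1}$. The line bundle
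\[
\Omega=|\la(\ad E)|\otimes\bigotimes_r|T_r|^{2j_r}
\]
therefore satisfies $\Omega\otimes\bar\Omega=|K_{\Bun}|^2$.

The generic point of $\Bun_i$ has no automorphisms, so there is a dense open substack $U_i$ which is a smooth variety. We let $\CH_i$ be the space of square-integrable sections of $\Omega$ over $U_i$, and put $\CH=\CH_0\oplus\CH_1$. Smooth sections with compact support in $U_i$ are called \emph{test sections}. The Hilbert space does not change when $U_i$ is shrunk.

\subsection{Hecke operators}

For $x\in C$ and a line $\ell\subset E_x$ let $E'=\ker(E\to E_x/\ell)$ and $\ell'=\ker(E'_x\to E_x)$. Both $\ad E$ and $\ad E'$ contain the sheaf $\ad_\ell$ of trace-free endomorphisms of $E$ preserving $\ell$. The quotients are $T=\Hom(\ell,E_x/\ell)$ and $T'=\Hom(\ell',E'_x/\ell')=T^{-1}K_x^{-1}$. Hence
\begin{equation}\label{iso}
\la(\ad E')=\la(\ad E)\otimes T^{-2}\otimes K_x^{-1}.
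\end{equation}
As $T$ is the tangent line to $\BP(E_x)$, we may follow \cite{EFK2,EFK4} and define
\begin{equation}\label{Hecke}
(\bH_xf)(E)=\frac1\pi\int_{\ell\in\BP(E_x)}f(E')\;\in\;\Omega_E\otimes|K_x|^{-1}.
\end{equation}
A local coordinate will be used to trivialise $K_x$ whenever convenient.

The operators $\bH_x$ exchange the two components. The pairs $(E,\ell)$ and $(E',\ell')$ play symmetric roles, and modifications at distinct points commute. So $\langle\bH_xf,f'\rangle=\langle f,\bH_xf'\rangle$ and $\bH_x\bH_y=\bH_y\bH_x$ whenever the integrals converge absolutely. Moreover $|\bH_xf|\leq\bH_x^+|f|$, where $\bH^+_x$ is the operator with all $s_r=0$, which has a positive kernel.

\subsection{Formulation of the correspondence}

\begin{defn}
An oper is a holomorphic operator $\pa_y^2+t(y):K^{-1/2}\to K^{3/2}$ on $C$ such that $t(y)=-j_r(j_r+1)y^{-2}+O(y^{-1})$ in a coordinate centred at $z_r$. It is real if its monodromy is conjugate to a subgroup of $\mathrm{SL}(2,\BR)$.
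\end{defn}

Opers form an affine space over $Q=H^0(K^2(Z))$, which has dimension $d$. The local exponents at $z_r$ are $\frac12\pm\ii s_r$. We recall the description of real opers by single-valued solutions, cf.\ \cite{Te,EFK3}.

\begin{lem}\label{real}
An oper $t$ is real if and only if there is a smooth real section $\chi$ of $|K|^{-1}$ on $C$ with $(\pa^2+t)\chi=0$ and
\begin{equation}\label{Liou}
|\pa\chi|^2-\chi\,\pa\bpa\chi=1.
\end{equation}
This section $\chi=\chi_t$ is unique up to sign. At a puncture, all $(y\pa)^a(\bar y\bpa)^b\chi_t$ are $O(|y|\log^2|y|)$.
\end{lem}
\begin{proof}
A real solution is locally $\sum c_{ab}u_a\bar u_b$, where $u_1,u_2$ are holomorphic solutions with Wronskian one and the matrix $c$ is Hermitian. The left side of \eqref{Liou} equals $-\det c$. A monodromy invariant $c$ with $\det c=-1$ exists exactly when the monodromy is conjugate into $\mathrm{SU}(1,1)\simeq\mathrm{SL}(2,\BR)$.

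Uniqueness follows from Schur's lemma, since the monodromy is irreducible. Indeed, for a solution $u$ with scalar monodromy, the residue theorem for $\pa\log u$ would give $\#\{u=0\}+n/2=1-g$, contradicting $2g-2+n>0$. The estimates follow from the Frobenius expansions of $u_1,u_2$.
\end{proof}

Write the complete metric of curvature $-1$ on $C$ as $4|dy|^2/\hyp^2$. The positive section $\hyp$ solves \eqref{Liou}, and is comparable to $|y|\log(1/|y|)$ at the punctures. Our main result is the following.

\begin{thm}\label{main}
\begin{itemize}
\item[a)] The operators $\bH_x$, $x\in C$, are compact, self-adjoint and mutually commuting operators on $\CH$, and $\|\bH_x\|\leq\hyp(x)$.
\item[b)] $\CH$ is the orthogonal sum of their joint eigenspaces, and these are one-dimensional. The eigenvalues are exactly the sections $\pm\chi_t$, with $t$ running over all real opers.
\end{itemize}
\end{thm}

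\begin{rem}
On each $\CH_i$ the products $\bH_x\bH_y$ thus have simple spectrum, in bijection with the real opers. For $g=0$ and $s_r\neq0$ this is the content of \cite[Theorem 1]{AT}, which is phrased by identifying $\CH_0$ with $\CH_1$. If all $s_r$ vanish, $\hyp$ belongs to the uniformising oper, so that $\|\bH_x\|=\hyp(x)$.

The relation to the Hitchin Hamiltonians is given by the operator oper equation of \cite{EFK2} for $n=0$, and of \cite[Proposition 3.10]{EFK4} for $g=0$. It shows that our eigenvectors are eigendistributions of the Hamiltonians with eigenvalue $t$. We will not use this equation.
\end{rem}

\section{Construction of the SoV transformation}

\subsection{Fourier transformation}

Fix $i\in\{0,1\}$. For a line bundle $A$ of degree $g-1+i$ put
\[
V_A=H^1(A^{-1}(-Z)),\qquad V_A^*=H^0(KA(Z)),\qquad \nu=\dim V_A=2g-2+n+i .
\]
A vector $e\in V_A$ defines an extension $0\to\CO\to E\to A\to0$ together with lines $\ell_r$ transversal to $\CO$. Let $P_i$ be the bundle over $\Pic^{g-1+i}(X)$ with fibres $\BP(V_A)$. Its points are pairs $(E,L)$, with $L$ a line subbundle transversal to all $\ell_r$ and $A=\Hom(L,E/L)$.

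The forgetful map $p:P_i\to\Bun_i$ has relative tangent complex $R\Gamma(A)$. It is therefore smooth exactly where $H^1(A)=0$, which is true for generic $A$, and $p^*K_{\Bun}=K_{P_i}\otimes\la(A)$. For $i=0$ it is generically finite, with Jacobian the canonical section $\theta$ of $\la(A)^{-1}$. If moreover $g=0$ it is birational, because $\CO(1)\oplus\CO$ has only one subbundle of degree one.

The graded pieces of $\ad E$ are $A^{-1},\CO,A$, and $T_r=A_{z_r}^{-1}$. A section $f$ of $\Omega$ thus pulls back to a function $F=p^*f$ on $V_A$ with values in the fixed line
\[
\Omega(A)=|\la(A^{-1})\la(\CO)\la(A)|\otimes\bigotimes_r|A_{z_r}|^{-2j_r}.
\]
Invariance under $\mathrm{Aut}(A)$ gives $F(ce)=|c|^{-2\kappa}F(e)$, where $\kappa=g-1+i-\sum_rj_r$ and $2\,\mathrm{Re}\,\kappa=\nu+i$. We define, in the sense of tempered distributions,
\[
\hat F(k)=\pi^{-\nu}\int_{V_A}d^{2\nu}e\;F(e)\,e^{2\ii\,\mathrm{Im}\langle k,e\rangle},\qquad k\in V_A^* .
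\]
We use two classical facts about homogeneous functions on $\BC^\nu$.
\begin{itemize}
\item[(F1)] For degrees with real part $-\nu$, the map $F\mapsto\hat F$ is unitary for the $L^2$-norms on the unit spheres \cite[Chapter IV, \S4]{SW}.
\item[(F2)] If $F$ is smooth away from the origin, so is $\hat F$ \cite[Theorem 7.1.18]{Ho}.
\end{itemize}

\subsection{Separation of Variables}

A non-zero section $k$ of $KA(Z)$ has a divisor $D=\sum_ay_a$ of degree $d+i$. This identifies the bundle with fibres $\BP(V_A^*)$ with $\Sym^{d+i}X$. Let $k_r\in A_{z_r}$ be the residue of $k$ at $z_r$. By Serre duality, $\hat F(k)$ lies in
\[
\Omega(A)\otimes|\det V_A|^2=|\la(\CO)\la(A)\la(KA)^{-1}|\otimes\bigotimes_r|A_{z_r}|^{-2j_r-2}.
\]
Multiplication by $k$ gives exact sequences
\begin{equation}\label{seqs}
0\to K^{-1}(-Z)\to A\to A|_D\to0,\qquad 0\to\CO(-Z)\to KA\to KA|_D\to0 .
\end{equation}
They identify $\la(\CO)\la(A)\la(KA)^{-1}$ with $\det Q\otimes\mathrm{Nm}_D(K)^{-1}$, holomorphically for all $D$. Here $\mathrm{Nm}_D(K)=\bigotimes_aK_{y_a}$ is the norm line. After fixing a basis $q_1,\dots,q_d$ of $Q$ we obtain a symmetric section of $\bigotimes_a|K_{y_a}|^{-1}$,
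\begin{equation}\label{defW}
(\sW f)(\bm y)=\hat F(k)\prod_r|k_r|^{2j_r+2}.
\end{equation}
In local trivialisations we write this as $\hat F=w\cdot\sW f$. The factor $w$ is $\prod_r|k_r|^{-2j_r-2}$ times the modulus of a nowhere vanishing holomorphic function of $(A,k)$.

To compute norms, let $D$ be reduced and disjoint from $Z$. The first sequence in \eqref{seqs} yields
\begin{equation}\label{long}
0\to H^0(A)\to\bigoplus_aK_{y_a}^{-2}\to Q^*\to H^1(A)\to0 .
\end{equation}
The first map is $\sigma\mapsto(\mathrm{Res}_{y_a}\,\sigma/k)_a$, and the second is evaluation of quadratic differentials. Thus $\la(A)=\bigotimes_aK_{y_a}^{-2}$, and for $i=0$ we have $\theta=\det q_b(y_a)$.

The Fourier transformation replaces $K_{P_i}=\la(\CO)\otimes\det V_A^{-1}$ by $\la(\CO)\otimes\det V_A$. The latter is $K_{\Sym}=\bigotimes_aK_{y_a}$. So $|F|^2$ takes values in $|K_{P_i}\la(A)|^2$, and with the identifications just made,
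\begin{equation}\label{modulus}
|\hat F|^2=|\sW f|^2\quad\text{in}\quad|K_{\Sym}\,\la(A)|^2=\bigotimes_a|K_{y_a}|^{-2}.
\end{equation}

For $i=0$ the density $|f|^2$ pulls back to $|\theta|^2|F|^2$, and $\theta$ depends only on $A$. Applying (F1) for each $A$ proves the following.

\begin{propn}\label{isom}
Let $d\mu=c\,|\det q_b(y_a)|^2\,d^{2d}\bm y$, and let $\CH_{\rm Skl}$ be the space of symmetric sections of $\bigotimes_a|K_{y_a}|^{-1}$ on $X^d$ which are square-integrable for $\mu$. For a suitable constant $c>0$, formula \eqref{defW} defines an isometry $\sS:\CH_0\to\CH_{\rm Skl}$. It is onto if $g=0$.
\end{propn}

\subsection{Relation to the Hecke operators}\label{secGamma}

We now take $i=1$. Pairs $(E,L)$ with $\deg A=m$ and with $\ell_r=L_{z_r}$ for $r$ in a set $I$ form a stack of dimension $m+2g-2+n-|I|$. So a generic $E\in\Bun_1$ has no subbundle with $m\leq g-2$, and none with $m=g$ and $|I|\geq2$. It has finitely many with $m=g$ and $|I|=1$. We shrink $U_1$ so that this holds everywhere.

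Let $\Gamma$ be the space of all pairs $(E,L)$ with $E\in U_1$ and $m=g$. It is smooth of dimension $d+1$. It is also a relative Quot scheme, since subsheaves of this degree are automatically saturated. After shrinking $U_1$ again, $\Gamma\to U_1$ is therefore a smooth proper family of curves $\Gamma_E$. The fibre $p^{-1}(E)$ is $\Gamma_E$ with finitely many points removed.

Let $\delta_r\in V_A$ be the functional $k\mapsto k_r$. By Riemann--Roch the $\delta_r$ span distinct lines. Write $e=u\delta_r+e'$ with $e'$ in a complement. Then $e'$ determines $E$, $L$ and the lines other than $\ell_r$, while $u$ is an affine coordinate for $\ell_r$, with $u=\infty$ at $\ell_r=L_{z_r}$. At that point $e'=0$ would give $E$ automorphisms. Hence $\Gamma$ is an open subset of the blow-up of $P_1$ along the sections $[\delta_r]$. By properness, a test section pulls back to a smooth section on this blow-up.

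\begin{lem}\label{asym}
For a test section on $U_1$, the function $F$ is locally integrable. Locally on $k\neq0$ one has
\[
\hat F=\Phi_0+\sum_r|k_r|^{-4j_r-2}\,\Phi_r
\]
with $\Phi_0,\Phi_r$ smooth in $(A,k)$. If $s_r=0$, the power of $|k_r|$ is replaced by $\log|k_r|$.
\end{lem}
\begin{proof}
By (F2) and a conic partition of unity we may assume that $F$ is supported in a narrow cone around $\BC\delta_r$. There $F=|u|^{4j_r}G(1/u,e')$, with $G$ smooth for $e'\neq0$. Homogeneity gives $F=O(|u|^{-2}|e'|^{1-\nu})$, which is locally integrable on the cone.

Transform first in $u$, for $|e'|=1$. The result decays rapidly in $k_r$. A term $|u|^{4j_r}u^{-a}\bar u^{-b}$ of the Taylor expansion of $G$, cut off near $u=0$, transforms to a smooth function plus a multiple of $|k_r|^{-4j_r-2}k_r^a\bar k_r^b$. For $s_r=0$ it is a multiple of $k_r^a\bar k_r^b\log|k_r|$ instead. By Borel's lemma the partial transform is $\varphi_0+|k_r|^{-4j_r-2}\varphi_1$, with $\varphi_0,\varphi_1$ smooth and rapidly decreasing in $k_r$.

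For general $e'$, homogeneity replaces $\varphi_0,\varphi_1$ by functions $|e'|^{\alpha}\varphi(k_r|e'|,e'/|e'|)$ with $\mathrm{Re}\,\alpha=1-\nu$, possibly multiplied by $\log|e'|$. These functions and their $k_r$-derivatives are integrable near $e'=0$. For large $e'$ they satisfy symbol estimates in $e'$, uniformly in $k_r$. Their Fourier transforms in $e'$ are thus smooth where the dual variable is non-zero. They are also smooth where $k_r\neq0$, by rapid decay.
\end{proof}

\begin{propn}\label{HS}
Let $f$ be a test section on $U_1$. Then $x\mapsto\bH_xf$ is a smooth map $C\to\CH_0$, and
\begin{equation}\label{symm}
(\sS\bH_xf)(y_1,\dots,y_d)=(\sW f)(x,y_1,\dots,y_d).
\end{equation}
In a coordinate centred at $z_r$,
\begin{equation}\label{punct}
\sS\bH_xf=|x|\big(|x|^{2\ii s_r}a(x)+|x|^{-2\ii s_r}b(x)\big),
\end{equation}
with $a,b$ smooth maps from a disc to $\CH_{\rm Skl}$. For $s_r=0$ the bracket is replaced by $a+b\log|x|$.
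\end{propn}
\begin{proof}
Let $\deg A=g-1$. There is an exact sequence $0\to\BC\delta_x\to V_{A(x)}\to V_A\to0$, where $\delta_x$ is evaluation at $x$. The fibre over $e$ parametrises the modifications of $E$ along the lines $\ell\neq L_x$. For these, $\ad_\ell$ has graded pieces $A^{-1}(-x),\CO,A$. Hence \eqref{iso} is the evident isomorphism $\Omega(A(x))=\Omega(A)\otimes|A_x|^2\otimes|K_x|^{-1}$, which is constant along the fibre. So $p^*\bH_xf$ is the integral of $F$ along $\delta_x$ with measure $d^2u/\pi$.

For generic $A$ the vector $\delta_x$ is not proportional to any $\delta_r$. Then $F$ decays at least like $|u|^{-3}$ along the fibres, and the integral converges absolutely to a locally integrable function. Its Fourier transform is the restriction of $\hat F$ to $V_A^*\subset V_{A(x)}^*$. This restriction exists because, by Lemma \ref{asym}, $\hat F$ is continuous in the transversal coordinate with values in $L^1_{\rm loc}$. The inclusion $V_A^*\subset V_{A(x)}^*$ adds $x$ to $D$, preserves the $k_r$, and is compatible with \eqref{seqs}. This gives \eqref{symm}.

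Locally $k_r$ is a unit times the product of the $y_a-z_r$ over those $y_a$ which are near $z_r$. Lemma \ref{asym} then gives the form \eqref{punct}. It also shows that $\sW f$, $a$, $b$ and their $x$-derivatives are bounded in the variables $y_a$, with a factor $O(|y_a-z_r|^{1/2})$ for each $y_a$ near a puncture. The $q_b$ have at most simple poles, so these bounds are square-integrable for $\mu$. By (F1), $\bH_xf\in\CH_0$, and smoothness follows.
\end{proof}

\subsection{Product states}

We write $\chi^{\otimes m}=\prod_a\chi(y_a)$ for a product over $m$ variables. If $g\geq1$ we fix a holomorphic one-form $\om\neq0$ on $X$. It defines the operator $D_\om=\om\pa+\frac12\om':K^{-1/2}\to K^{3/2}$. In $d+1$ variables we put
\[
\Delta_\om=\sum_{a=0}^d(-1)^a\det\big(q_b(y_c)\big)_{c\neq a}\,D_\om^{(a)},
\]
where $D_\om^{(a)}$ acts on $y_a$. Note that $|\Delta_\om\chi^{\otimes(d+1)}|^2$ is a density on $X^{d+1}$.

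\begin{lem}\label{orth}
As $t$ runs over the real opers, the $\chi_t^{\otimes d}$ are non-zero, mutually orthogonal vectors of $\CH_{\rm Skl}$. For $g\geq1$ the same holds for the $\Delta_\om\chi_t^{\otimes(d+1)}$ in $L^2(X^{d+1})$.
\end{lem}
\begin{proof}
The scalar products in question are constant multiples of $\det\langle\phi_b,\phi'_c\rangle$. Here $\phi_b$ runs through $q_1\chi_t,\dots,q_d\chi_t$, together with $D_\om\chi_t$ in the second case, and $\phi'_c$ is defined likewise from $t'$. All these sections are square-integrable by Lemma \ref{real}.

The $\phi_b$ are linearly independent. Indeed, $D_\om\chi_t=q\chi_t$ would force $\pa\bpa\log|\chi_t|=0$, contrary to \eqref{Liou}. So the determinant is positive for $t=t'$.

If $t\neq t'$, put $q=t-t'\in Q$. Each $\eta=\overline{\phi'_c}$ satisfies $(\pa^2+t')\eta=0$. Hence
\[
\int_X q\chi_t\,\eta=\int_X\pa(\chi_t\,\pa\eta-\eta\,\pa\chi_t)=0,
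\]
the boundary terms at the punctures being $O(\ep\log^4\ep)$. The rows of the matrix are therefore dependent.
\end{proof}

\section{Proof of the analytic Langlands correspondence}

We deduce Theorem \ref{main} from two results, Theorems \ref{opL} and \ref{descent}. They are proven in Sections \ref{secL} and \ref{secD}. The first is an operator version of \eqref{Liou}.

\begin{thm}\label{opL}
Suppose that all $\bH^+_x$ map test sections on $U_i$ to square-integrable sections. Let $f,f'$ be test sections on $U_i$. Then $B(x,y)=\langle\bH_xf,\bH_yf'\rangle$ is smooth near the diagonal of $C\times C$, and
\begin{equation}\label{opLiou}
-\tfrac12(\pa_x-\pa_y)(\bpa_x-\bpa_y)B\,\big|_{y=x}=\langle f,f'\rangle .
\end{equation}
\end{thm}

\subsection{Boundedness}

By Proposition \ref{HS}, Theorem \ref{opL} applies for $i=1$. Let $f$ be a test section on $U_1$ of norm one. Put
\[
\xi(x)=\bH_xf,\qquad h=\|\xi\|^2,\qquad N=\|\pa\xi\|^2+\|\bpa\xi\|^2 .
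\]
Equation \eqref{opLiou} reads $N-2\,\mathrm{Re}\langle\pa\bpa\xi,\xi\rangle=2$, so that $\pa\bpa h=2N-2$. The Cauchy--Schwarz inequality gives $|\pa h|^2\leq2Nh$. Thus $\pa\bpa\log h\geq-2/h$ where $h>0$, while $\pa\bpa\log\hyp^2=-2/\hyp^2$.

It follows that $\log(h/\hyp^2)$ is strictly subharmonic wherever it is positive. By \eqref{punct} it is bounded above near the punctures. Its positive part therefore extends to a subharmonic function on $X$. This function is constant, and strictness forces it to vanish. We have shown
\[
\|\bH_xf\|\leq\hyp(x)\,\|f\| .
\]

The same bound holds for $\bH_x^+$. By monotone convergence and domination, \eqref{Hecke} converges almost everywhere for every $f\in\CH_1$ and obeys the bound. By symmetry it defines the adjoint operator on $\CH_0$. So the $\bH_x$ are bounded, self-adjoint and commuting, and $\|\bH_x\|\leq\hyp(x)$.

Theorem \ref{opL} now applies for $i=0$ too. Smoothness of $B$ implies that the difference quotients of $\bH_xf$ are Cauchy, and likewise for higher derivatives. So $\bH_xf$ is smooth in $x$ for all test sections, and $\bH_x$ is strongly continuous.

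Write $\pa_x$ as the derivative along the diagonal minus $\pa_y$. Then \eqref{opLiou} becomes a relation between derivatives of the functions $\langle\bH_xf,\pa^a\bpa^b\bH_xf'\rangle$, which depend continuously on $f$. Hence \eqref{opLiou} holds in the sense of distributions for every $f\in\CH$ and every test section $f'$. In particular the $\bH_x$ have no common kernel.

\subsection{Existence of an eigenbasis}

We use \eqref{symm} to define $\sW f$ for every $f\in\CH_1$. By density it is still symmetric in its $d+1$ variables almost everywhere.

Let $\bH_{\bm x}=\bH_{x_1}\cdots\bH_{x_d}$, and let $f\in\CH_i$ with $i\equiv d \pmod 2$. By the symmetry of $\sW$ and the commutativity of the $\bH_x$, the function $(\sS\bH_{\bm x}f)(\bm y)$ is symmetric in all $2d$ variables. For real $\phi\in\CH_{\rm Skl}$ put $\mathbf K_\phi=\int d\mu(\bm x)\,\phi(\bm x)\bH_{\bm x}$. This integral converges because $\hyp^{\otimes d}\in\CH_{\rm Skl}$. Exchanging $\bm x$ and $\bm y$ gives
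\[
(\sS\mathbf K_\phi f)(\bm y)=\langle\sS\bH_{\bm y}f,\phi\rangle=\langle f,\bH_{\bm y}\sS^*\phi\rangle,
\qquad
\int d\mu(\bm y)\,\|\bH_{\bm y}\sS^*\phi\|^2\leq\|\hyp^{\otimes d}\|^2\|\phi\|^2 .
\]
So $\mathbf K_\phi$ is Hilbert--Schmidt on $\CH_i$. As $\bH_x$ exchanges the components, $\bH_x\mathbf K_\phi=\mathbf K_\phi\bH_x$ is compact on all of $\CH$.

These compact operators are self-adjoint and commute. A vector in their common kernel is killed by all $\bH_x\bH_{\bm x}$. It is then killed by all $\bH_x^{d+1}$, hence by all $\bH_x$, and so is zero. Thus $\CH$ is a sum of finite-dimensional subspaces invariant under the $\bH_x$, and it has an orthonormal basis of joint eigenvectors.

\subsection{SoV-transform of eigenstates}\label{seceig}

Let $\psi=\psi_0+\psi_1$ be a joint eigenvector with eigenvalue $\chi$. The identity $\chi(x)\langle\psi,f'\rangle=\langle\psi,\bH_xf'\rangle$ for test sections $f'$ shows that the real section $\chi$ is smooth. Equation \eqref{opLiou} with $f=\psi$ then gives \eqref{Liou}. In particular $\chi\not\equiv0$. Since $\bH_x\psi_1=\chi(x)\psi_0$ and $\bH_x\psi_0=\chi(x)\psi_1$, each of $\psi_0,\psi_1$ is non-zero and determines the other.

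By \eqref{Liou}, $\chi$ and $\bpa\chi$ have no common zero. Differentiating \eqref{Liou} gives $\bpa\chi\,\pa^2\chi=\chi\,\bpa\pa^2\chi$. So
\[
t=-\pa^2\chi/\chi=-\bpa\pa^2\chi/\bpa\chi
\]
is a well-defined holomorphic function in each chart, and $(\pa^2+t)\chi=0$.

To find the behaviour of $t$ at $z_r$, pair \eqref{punct} with $\sS\psi_0$, choosing $f$ with $\langle f,\psi_1\rangle\neq0$. This shows that $\chi$ has the form \eqref{punct} with scalar $a,b$. Put $u=\chi/|x|$ and $\vartheta=x\pa$. Then $u$, $\bar\vartheta u$ and $\vartheta\bar\vartheta u$ are $O(\log|x|)$, while $(\vartheta^2+s_r^2)u$ and its $\bar\vartheta$-derivative are $O(|x|\log|x|)$. The two equations for $\chi$ become
\[
(\vartheta^2+s_r^2)u=-\tau u,\qquad |\bar\vartheta u|^2-u\,\vartheta\bar\vartheta u=1,
\qquad\text{where }\tau=x^2t-\tfrac14-s_r^2 .
\]
The first shows that $\tau u$ and $\tau\bar\vartheta u$ are $O(|x|\log|x|)$. The second gives $|u|+|\bar\vartheta u|\geq c/\log(1/|x|)$ with $c>0$. Hence $\tau\to0$. So $t$ is an oper, it is real by Lemma \ref{real}, and $\chi=\pm\chi_t$.

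Finally, $\sW\psi_1=\chi(x)(\sS\psi_0)(\bm y)$ is symmetric in $d+1$ variables, and $\chi\neq0$ almost everywhere. This forces
\begin{equation}\label{prod}
\sS\psi_0=c_\psi\,\chi^{\otimes d},\qquad\sW\psi_1=c_\psi\,\chi^{\otimes(d+1)},\qquad c_\psi\neq0 .
\end{equation}
As $\sS$ is injective, the eigenspaces are one-dimensional. The vector $\psi_0-\psi_1$ has eigenvalue $-\chi$, so both signs occur.

\subsection{Compactness}

It suffices to show that any sequence of eigenvalues $\chi_l$ belonging to distinct opers has a subsequence tending to zero at a given point $x$. By \eqref{Liou},
\begin{equation}\label{sub}
\pa\bpa\chi_l^2=4|\pa\chi_l|^2-2 .
\end{equation}
Together with $|\chi_l|\leq\hyp$ this bounds $\pa\chi_l$ in $L^2_{\rm loc}(C)$. By Rellich's theorem a subsequence converges almost everywhere to some $\chi_\infty$. By dominated convergence $\chi_l^{\otimes d}\to\chi_\infty^{\otimes d}$ in $\CH_{\rm Skl}$. The vectors $\chi_l^{\otimes d}$ are orthogonal by Lemma \ref{orth}, so $\chi_\infty=0$.

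By \eqref{sub}, $\chi_l(y)^2+2|y-x|^2$ is subharmonic. So $\chi_l(x)^2$ is at most $\ep^2$ plus the mean of $\chi_l^2$ over the disc of radius $\ep$ about $x$. Letting $l\to\infty$ and then $\ep\to0$ gives $\chi_l(x)\to0$. This proves part a) of Theorem \ref{main}.

\subsection{Every real oper occurs}

Suppose that a real oper $t$ does not occur in the spectrum. By \eqref{prod} and Lemma \ref{orth}, the non-zero vector $\chi_t^{\otimes d}$ is orthogonal to the image of $\sS$. For $g=0$ this contradicts Proposition \ref{isom}.

For $g\geq1$, let $X^\circ\subset C^{d+1}$ be the dense open set of tuples of distinct points at which all $d\times d$ minors of $(q_b(y_a))$ are non-zero. By \eqref{symm} and the norm bound, $\sW:\CH_1\to L^2_{\rm loc}(X^\circ)$ is continuous.

\begin{thm}\label{descent}
Let $g\geq1$. There is a non-zero multiple of an isometry $\sT:\CH_1\to L^2(X^{d+1})$ such that $\sT f=\Delta_\om\sW f$ as distributions on $X^\circ$. Its image contains $\Delta_\om\chi_t^{\otimes(d+1)}$ for every real oper $t$.
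\end{thm}

The components $\psi_1$ of the eigenvectors span a dense subspace of $\CH_1$. If $t$ did not occur, then by \eqref{prod} and Lemma \ref{orth} the non-zero vector $\Delta_\om\chi_t^{\otimes(d+1)}$ would be orthogonal to the image of $\sT$, which contains it. This contradiction completes the proof of Theorem \ref{main}. \hfill$\square$

\section{Collision of two Hecke modifications}\label{secL}

We now prove Theorem \ref{opL}. Work in a disc in $C$ with coordinate $z$. Let $R$ be the space of pairs $E''\subset E$ with $E\in U_i$ and $E/E''$ of length two, supported on a divisor $D=x+y$ in the disc. Let $\tilde R$ be the space of flags $E''\subset E'\subset E$ of modifications at $x$ and then at $y$. By the hypothesis, Fubini's theorem applies and gives
\begin{equation}\label{double}
B(x,y)=\frac1{\pi^2}\int_{\tilde R_{x,y}}f(E'')\,\overline{f'(E)},
\end{equation}
where $\tilde R_{x,y}$ is the fibre over $(x,y)$. Put $\ep=(x-y)/2$ and $\zeta=\ep^2$. Then $x+y$ and $\zeta$ are coordinates for $D$, and the operator in \eqref{opLiou} is $-\frac12\pa_\ep\bpa_\ep$.

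\subsection{The integration measure}

Call a point of $R$ a \emph{vertex} if $E''=E(-x)$. Away from the vertices $E/E''\simeq\CO_D$, the map $(E''\subset E)\mapsto(E,D)$ is a submersion, and $\tilde R$ is obtained from $R$ by ordering $D$. There we let $\varpi$ be any local relative volume form for this map.

Near a vertex choose a local frame $b_1,b_2$ of $E$. Then $E''=(z-M)E$ for a unique constant matrix
\[
M=\frac{x+y}2+\begin{pmatrix}m_0&m_+\\ m_-&-m_0\end{pmatrix},\qquad m_0^2+m_+m_-=\zeta .
\]
Here we let $\varpi=dm_0\wedge dm_+\wedge dm_-/d\zeta=\pm\,dm_0\wedge dm_+/m_+$.

Coordinates $u,u'$ on $\tilde R$ are obtained by letting $E'$ be spanned by $b_1'=b_1+ub_2$ and $b_2'=(z-x)b_2$, and $E''$ by $(z-y)b_1'$ and $b_2'+u'b_1'$. One finds $m_0=uu'-\ep$ and $m_+=-u'$. Hence $\varpi$ pulls back to $\pm\,du\wedge du'$, which vanishes nowhere. The other charts differ by a change of frame.

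Iterating \eqref{iso} therefore shows that, in local trivialisations of $\Omega$, the inner integration in \eqref{double} has density $|\beta|\,|\varpi|^2$ with $\beta$ holomorphic and nowhere zero on $\tilde R$. For $x\neq y$ the two modifications commute, so $\beta^2$ descends to $R$ there. Since $\tilde R\to R$ is proper, $\beta^{\pm2}$ are locally bounded on $R$, and they extend holomorphically by Riemann's theorem. Thus $|\beta|$ is a smooth positive function on $R$.

Over a vertex we have $x=y$ and $u'=0$, and the second modification is along $\ell'$. The composite of the two isomorphisms \eqref{iso} is then the identity of $\la(\ad E)$, combined with the trivialisation of $T\otimes T'\otimes K_x$. The latter sends $\pa_u\otimes\pa_{u'}\otimes dz$ to $1$. So $|\beta|=1$ at the vertices, if $\Omega_{E(-x)}$ is identified with $\Omega_E$.

We now split \eqref{double} by a partition of unity on $R$.

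\subsection{Contributions away from the vertices}

Here the map $(E''\subset E)\mapsto(E'',D)$ to $\Bun\times\Sym^2C$ is a smooth morphism. Indeed, its fibres are open in the space of free rank one $\CO_D$-submodules of $E''(D)|_D$. So $R$ is locally a product $R_0\times\{D\}$ in which the parabolic bundle $E''$ depends only on the first factor.

The function $f(E'')$ is locally integrable on $R_0$. This is because $\langle\bH_x^+f_+,\bH_y^+f'_+\rangle<\infty$ for non-negative test sections with $f_+\geq|f|$ and with $f'_+$ positive at the bundle $E$ in question. All the other factors in the integrand are smooth. The contribution is thus a smooth function of $x+y$ and $\ep^2$, and $\pa_\ep\bpa_\ep$ annihilates it at $\ep=0$.

\subsection{Contribution of the vertices}

Near a vertex $E''$ lies in $U_i$, so the integrand is smooth. As $\tilde R$ is smooth over the space of pairs $(x,y)$, the contribution is smooth in $(x,y)$.

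Fix $E$ and $x+y$. The inner integral is then
\[
I(\zeta)=\int_{m_0^2+m_+m_-=\zeta}G\,|\varpi|^2,\qquad G\in C_c^\infty(\BC^3),\quad G(0)=f(E).
\]
By stationary phase,
\[
\int d^2\zeta\;I(\zeta)\,e^{2\ii\,\mathrm{Re}(\tau\zeta)}=\int_{\BC^3}d^6m\;G\,e^{2\ii\,\mathrm{Re}\,\tau(m_0^2+m_+m_-)}
=\frac{\pi}{2|\tau|}\cdot\frac{\pi^2}{|\tau|^2}\,G(0)+O(|\tau|^{-4}).
\]
The same transform of $|\zeta|$ is $-\pi/(4|\tau|^3)$. Hence $I+2\pi^2G(0)|\zeta|$ is of class $C^{1,1/2}$ near zero, and
\[
I(\ep^2)=I(0)+c_1\ep^2+c_2\bar\ep^2-2\pi^2f(E)\,|\ep|^2+O(|\ep|^3).
\]
So $-\frac12\pa_\ep\bpa_\ep(\pi^{-2}I)=f(E)$ at $\ep=0$. Integrating against $\overline{f'(E)}$ gives \eqref{opLiou}. \hfill$\square$

\section{Descent of product states}\label{secD}

It remains to prove Theorem \ref{descent}. Let $g\geq1$ and $i=1$, and recall the family $\Gamma\to U_1$ from Section \ref{secGamma}.

\begin{lem}\label{conn}
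The curves $\Gamma_E$ are connected.
\end{lem}
\begin{proof}
Two distinct points of $\Gamma_E$ give an inclusion $L_1\oplus L_2\subset E$ of colength $g$. Up to twisting, such data are parametrised by $L_1^{-1}L_2\in\Pic^0(X)$, a point of the irreducible Quot scheme of length $g$ quotients of $L_1^{-1}\oplus L_2^{-1}$, and the lines $\ell_r$. They therefore form an irreducible stack, in which the complement of the diagonal in $\Gamma\times_{U_1}\Gamma$ is open. So $\Gamma\times_{U_1}\Gamma$ is connected. The finite \'etale cover of $U_1$ in the Stein factorisation of $\Gamma\to U_1$ then has degree one.
\end{proof}

\subsection{Differential equation}

Let $\mathcal B\subset\Pic^g(X)$ be a polydisc on which $H^1(A)=0$. Such polydiscs cover the images of $\Gamma$ and of $X^\circ$. Over $\mathcal B$ choose a Poincar\'e bundle, a holomorphic trivialisation $V_A\simeq V$, and a generator $\sigma$ of the line $H^0(A)$.

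The map $\mathcal B\times V\to\Bun_1$ is smooth. Its relative tangent bundle is an extension of $H^0(A)$ by the line of the Euler field. Lift $\sigma$ to a holomorphic section $v$ of this bundle. By averaging over $\mathrm U(1)$ we may take $v$ homogeneous of degree one in $e$. It acts on $p^*\Omega$ by a holomorphic first order operator $\CV$ which kills pull-backs. Being holomorphic on all of $V$ and homogeneous, $\CV$ has the form
\[
\CV=(\text{linear in }e)\,\pa_A+(\text{quadratic in }e)\,\pa_e+(\text{linear in }e).
\]
Its Fourier transform $\sL$ is therefore a holomorphic differential operator of order at most two in $(A,k)$.

We need two properties of $v$. First, it moves $A$ in the direction $\pm2\,\sigma\cup e\in H^1(\CO)$. Indeed, in the Dolbeault description of $E$, the commutator of the upper triangular $e$ with the lower triangular $\sigma$ is $\mathrm{diag}(e\sigma,-e\sigma)$. By Abel's theorem $\varphi=\sum_a\int^{y_a}\om$ is a function on $\mathcal B$. Rescaling $v$ by a universal constant, we obtain
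\begin{equation}\label{vphi}
[\CV,\varphi]=-2\langle\sigma\om,e\rangle,\qquad[\sL,\varphi]=-2\,\pa_{\sigma\om},
\end{equation}
where $\pa_{\sigma\om}$ is the derivative along $\sigma\om\in V_A^*$.

Second, $v$ vanishes at $e=0$ and is tangent to $\mathcal B\times\BC\delta_r$. On the latter set $E=\CO\oplus A$, with $\ell_s=A_{z_s}$ for $s\neq r$, and $\sigma$ generates automorphisms of the bundle which move only $\ell_r$.

For a test section $f$, the distribution $\CV F$ is supported on these submanifolds. Cut $F$ off at distance $\ep$ from them. By tangency, $v$ applied to the cut-off function stays bounded, and $F$ is locally integrable. Letting $\ep\to0$ gives $\CV F=0$, and hence $\sL\hat F=0$.

Let $\rho_a=\mathrm{Res}_{y_a}(\sigma/k)$. By \eqref{long}, on $X^\circ$ we have
\begin{equation}\label{rho}
\textstyle\sum_a\rho_a\,q(y_a)=0\quad(q\in Q),\qquad\rho_a=\gamma\,(-1)^a\det\big(q_b(y_c)\big)_{c\neq a},
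\end{equation}
where $\gamma$ represents $\sigma$ in $\la(A)=\bigotimes_aK_{y_a}^{-2}$.

\begin{propn}\label{Lform}
For any oper $t$ and any $\Phi(\bm y)$ on $X^\circ$,
\begin{equation}\label{Lformula}
\sL(w\Phi)=w\sum_a\rho_a\big(\pa_a^2+t(y_a)\big)\Phi,\qquad
\pa_{\sigma\om}(w\Phi)=-w\gamma\,\Delta_\om\Phi .
\end{equation}
\end{propn}
\begin{proof}
Write $\sL(w\Phi)=w\,\sL_y\Phi$. The operator $\sL_y$ is holomorphic of order at most two in the $y_a$. It kills $\sW f$ for test sections, and by continuity for all $f\in\CH_1$. By \eqref{prod} it kills $\chi_{t_0}^{\otimes(d+1)}$ for some real oper $t_0$. Now $\chi_{t_0}=\sum c_{ab}u_a\bar u_b$ with $c$ invertible. So $\sL_y$ kills every product $\prod_au^{(a)}(y_a)$ of local holomorphic solutions of $t_0$.

Write $\sL_y=\sum_ar_a(\pa_a^2+t_0(y_a))+\mathsf R$, where $\mathsf R$ has order at most one in each variable. The value and first derivative of each $u^{(a)}$ at a point are arbitrary, so $\mathsf R=0$. It follows that $[\sL_y,\varphi]=2\sum_ar_aD_\om^{(a)}$.

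On the other hand, differentiating $(k+\ep\sigma\om)(y_a)=0$ gives $\pa_{\sigma\om}y_a=-\om(y_a)\rho_a$. Comparing first order terms in \eqref{vphi} yields $r_a=\rho_a$. The full identity \eqref{vphi} is then the second formula in \eqref{Lformula}. By \eqref{rho}, $t_0$ may be replaced by any oper in the first.
\end{proof}

\subsection{The isometry}

By \eqref{vphi}, the invariant one-form $d\varphi$ on $\Pic^g(X)$ restricts on $\Gamma_E$ to a constant multiple of $\sigma\mapsto\langle\sigma\om,e\rangle$. The form $\ii\,d\varphi\wedge d\bar\varphi$ is closed, and $\Gamma\to U_1$ is smooth and proper. So its integral over $\Gamma_E$ does not depend on $E$, and it is positive since $\sigma\om\neq0$. For every measurable section $f$ we obtain
\begin{equation}\label{norm1}
\int_{P_1}\frac{|\langle\sigma\om,e\rangle F|^2}{|\sigma|^2}=c_\om\|f\|^2,\qquad c_\om>0 .
\end{equation}
The function $G=\langle\sigma\om,e\rangle F$ has a degree with real part $-\nu$, so (F1) applies to it. Define $\sT f=-\hat G/(w\gamma)$. By \eqref{modulus} and \eqref{norm1}, $\sT$ is a non-zero multiple of an isometry. For test sections $\hat G=\pa_{\sigma\om}\hat F$, so $\sT f=\Delta_\om\sW f$ on $X^\circ$ by \eqref{Lformula}. By continuity this holds for all $f\in\CH_1$.

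\subsection{Construction of the eigenfunction}

Let $t$ be any real oper, and put $\Phi=\chi_t^{\otimes(d+1)}$. By Lemma \ref{real}, $w\Phi$ has at most logarithmic singularities on $k\neq0$. Its degree has real part $1-\nu$, so it is locally integrable on $\mathcal B\times V^*$. Let $F$ be the homogeneous distribution with $\hat F=w\Phi$. It is defined independently of the choices made over $\mathcal B$.

We claim that \eqref{Lformula} holds for this $\Phi$ as an identity of distributions on $\mathcal B\times V^*$. Both sides have a degree with real part $-\nu>-2\nu$, so there can be no discrepancy supported at $k=0$. On $k\neq0$ we regard $\sL$ as an operator between line bundles on $\Sym^{d+1}X$ and pull back to $X^{d+1}$. The volume form acquires the factor $|J|^2$, where $J$ is a local equation of the union of the diagonals. The pairing of $\sL(w\Phi)$ with a test function $\phi$ is then a constant times
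\[
\sum_a\int d^{2(d+1)}\bm y\;\Phi\;\big(\pa_a^2+t(y_a)\big)\big(\rho_a|J|^2w\,\phi\big).
\]
Since $\sigma/k$ is a section of $K^{-1}(-Z)$ with poles on $D$, the product $\rho_aJ$ is holomorphic and vanishes at $y_a=z_r$. As a function of $y_a$, the expression $\rho_a|J|^2w\phi$ is thus smooth on $C$. Near $z_r$ it is $(y_a-z_r)|y_a-z_r|^{-2j_r-2}$ times a smooth function.

By Lemma \ref{real} each term is absolutely integrable, and we may integrate by parts in $y_a$ with boundary terms $O(\ep\log^2\ep)$. This proves the first identity. The same computation applies to $\varphi\Phi$, and by \eqref{vphi} it proves the second.

As $(\pa^2+t)\chi_t=0$, we conclude that $\CV F=0$. Complex conjugation replaces $j_r$ by $\bar j_r$ and leaves $\chi_t$ unchanged, so $F$ is also killed by the antiholomorphic counterpart of $\CV$. Thus $F$ is locally constant along the fibres of the submersion $p^{-1}(U_1)\to U_1$. These fibres are connected by Lemma \ref{conn}. Hence $F=p^*f$ there, for a distribution $f$ on $U_1$.

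The Fourier transform of $G=\langle\sigma\om,e\rangle F$ is $-w\gamma\,\Delta_\om\Phi$. By Lemma \ref{orth} and (F1), $G$ is a function with $\int_{P_1}|G|^2/|\sigma|^2<\infty$. Every fibre contains points where $\langle\sigma\om,e\rangle\neq0$, so $f$ is locally square-integrable. The complement of $p^{-1}(U_1)$ has measure zero, so \eqref{norm1} shows that $f\in\CH_1$. By the definition of $\sT$,
\[
\sT f=\Delta_\om\chi_t^{\otimes(d+1)} .
\]
This proves Theorem \ref{descent}. \hfill$\square$

\begin{thebibliography}{EFK4}\small
\bibitem[Ah]{Ah} L. Ahlfors, \emph{An extension of Schwarz's lemma}, Trans. Amer. Math. Soc. 43 (1938), 359--364.
\bibitem[AT]{AT} F. Ambrosino, J. Teschner, \emph{Analytic Langlands correspondence from Separation of Variables}, arXiv:2510.06991.
\bibitem[DT]{DT} D. Dinh, J. Teschner, \emph{Classical limit of the geometric Langlands correspondence for $SL(2,\BC)$}, arXiv:2312.13393.
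\bibitem[Dr]{Dr} V. Drinfeld, \emph{Two-dimensional $\ell$-adic representations of the fundamental group of a curve over a finite field and automorphic forms on $GL(2)$}, Amer. J. Math. 105 (1983), 85--114.
\bibitem[EFK1]{EFK1} P. Etingof, E. Frenkel, D. Kazhdan, \emph{An analytic version of the Langlands correspondence for complex curves}, arXiv:1908.09677.
\bibitem[EFK2]{EFK2} P. Etingof, E. Frenkel, D. Kazhdan, \emph{Hecke operators and analytic Langlands correspondence for curves over local fields}, Duke Math. J. 172 (2023), 2015--2071.
\bibitem[EFK3]{EFK3} P. Etingof, E. Frenkel, D. Kazhdan, \emph{Analytic Langlands correspondence for $PGL_2$ on $\BP^1$ with parabolic structures over local fields}, arXiv:2106.05243.
\bibitem[EFK4]{EFK4} P. Etingof, E. Frenkel, D. Kazhdan, \emph{A general framework for the analytic Langlands correspondence}, arXiv:2311.03743.
\bibitem[Fr]{Fr} E. Frenkel, \emph{Affine algebras, Langlands duality and Bethe ansatz}, arXiv:q-alg/9506003.
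\bibitem[GT]{GT} D. Gaiotto, J. Teschner, \emph{Quantum analytic Langlands correspondence}, SciPost Phys. 18 (2025), 144.
\bibitem[Ho]{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
\bibitem[Kl]{Kl} D. Klyuev, \emph{Analytic Langlands correspondence for $PGL_2(\BC)$ on a genus one curve with parabolic structures}, arXiv:2311.13030.
\bibitem[KO]{KO} M. Kontsevich, A. Odesskii, \emph{Multiplication kernels}, arXiv:2105.04238.
\bibitem[Sk]{Sk} E. Sklyanin, \emph{Separation of variables in the Gaudin model}, J. Soviet Math. 47 (1989), 2473--2488.
\bibitem[SW]{SW} E. Stein, G. Weiss, \emph{Introduction to Fourier Analysis on Euclidean Spaces}, Princeton University Press, 1971.
\bibitem[Te]{Te} J. Teschner, \emph{Quantisation conditions of the quantum Hitchin system and the real geometric Langlands correspondence}, arXiv:1707.07873.
\end{thebibliography}

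\end{document}
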